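# Positivity Detection and the Faithfulness of the 2-Braid Group in All Coxeter Types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give three axioms for an action of a generalised braid group on a triangulated category with a finite length heart. We prove that under these axioms a braid is positive if and only if it is left t-exact. In particular, the action is faithful. The axioms hold for zigzag algebras of every Coxeter type over every field. We deduce Rouquier's conjecture on the faithfulness of the 2-braid group for every Coxeter system and every realisation over a field of any characteristic. We also show that twists along any tree of $d$-spherical objects, $d\neq1$, generate the Artin group of the tree, and that every Artin group is quasi-lattice ordered.

## 1. Background and Outline of the Paper

Khovanov and Seidel [KS02] proved that the type $A$ braid group acts faithfully on complexes of projective modules over a zigzag algebra. Nge's thesis [Nge23], partly joint with Heng, obtains the type $B$ analogue by folding $A_{2n-1}$. It then deduces the type $B$ case of Rouquier's conjecture [Rou06, Conjecture 9.8], which predicts that distinct braids have non-isomorphic Rouquier complexes.

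Faithfulness is also known in type $ADE$ [BT11], where it holds for $d$-spherical objects with $d\ne1$ [NV19], in affine type $A$ [GTW17], and for free groups [Lic16]. Jensen [Jen17] proved Rouquier's conjecture in all finite types. Heng and Licata constructed zigzag actions in every Coxeter type and conjectured their faithfulness [HL24, Conjecture 7.10].

The closest earlier work is OpenAI's pair of preprints on the $K(\pi,1)$ conjecture [Ope26a] and on parabolic intersections [Ope26b]. The second computes the stabiliser of a family of framing projectives over a particular complex zigzag algebra with added vertices, and so solves the word problem. We regard bare faithfulness for that algebra as essentially contained there.

Our main theorem determines the positive monoid $A^+$ as well as the kernel. It needs no frame, ground field, formality or Calabi–Yau property. The *reflection actions* to which it applies are defined in Section 2.2.

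**Theorem A** (= Theorem 4.2). *Suppose that a generalised braid group $A$ has a reflection action on $\mathcal D$, with heart $\mathcal H$. Let $X\in\mathcal H$ have a simple subobject of every colour. Then*
$$gX\in\mathcal D^{\ge0}\iff g\in A^+ .$$
*In particular, the stabilisers of $X$ and of $\mathcal H$ are trivial.*

**Theorem B** (= Theorems 5.2 and 5.4). *Theorem A applies to the zigzag algebra of any unfolding of any Coxeter system, over any field. Moreover, for $d\neq1$, the twists along any balanced configuration of $d$-spherical objects generate the Artin group of its graph. Every tree configuration is balanced.*

**Theorem C** (= Theorem 6.1). *For every Coxeter system of finite rank and every realisation over a field, distinct braids have non-isomorphic Rouquier complexes.*

To our knowledge these statements are new in this generality. Their proofs use no result of [Ope26a, Ope26b], but they do use ideas from there: counting cohomology with positive weights, comparing the counts with harmonic vectors, taking convex hulls of dimension vectors of subobjects, and lowering paths of cosets. Reading divisors from extremal cohomology goes back to [BT11]. Formula (2.2) is modelled on the Harder–Narasimhan polytopes of [BKT14]. The new ingredients are a folding argument that compares neighbouring apartments, and an induction through all links of the Artin complex, including the non-spherical ones.

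### Outline of the paper

Section 2 introduces reflection actions. Section 3 proves a connectedness statement for heights on the Artin complex, from which Section 4 deduces Theorem A. Section 5 treats zigzag algebras and spherical objects. Section 6 constructs a functor from the Hecke category to zigzag bimodules and proves Theorem C.

## 2. Generalised Artin Groups and Reflection Actions

### 2.1 Generalised braid groups

Let $(W,S)$ be a Coxeter system with $S$ finite and Coxeter matrix $(m_{st})$. Let $A$ be its Artin group and $A^+$ the submonoid generated by the standard generators $\sigma_s$. Let $\ell:A\to\mathbb Z$ send each $\sigma_s$ to $1$. Write $\sigma_w$ for the positive lift of $w\in W$.

For $T\subseteq S$, the subgroup $A_T$ is the Artin group of $(W_T,T)$ [vdL83]. We call $T$ *spherical* if $W_T$ is finite, and then $\Delta_T$ denotes the lift of the longest element. Order $A_T$ by $h\le h'$ if $h'\in A_T^+h$. For spherical $T$ we use two facts from [BS72]. Any two elements of $A_T$ have a common upper bound and a common lower bound. An element of $A_T^+$ that is left divisible by $\sigma_s$ and $\sigma_t$ is left divisible by $\Delta_{\{s,t\}}$.

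For $s\neq t$ fix numbers $c_{st}=c_{ts}$, equal to $2\cos(\pi/m_{st})$ if $m_{st}<\infty$ and at least $2$ otherwise. Give $V=\bigoplus_s\mathbb R\alpha_s$ the form with $(\alpha_s,\alpha_s)=2$ and $(\alpha_s,\alpha_t)=-c_{st}$. Then $W$ acts by $s(v)=v-(\alpha_s,v)\alpha_s$. Inequalities in $V$ are coordinatewise. We have $w\alpha_s\ge0$ if $ws>w$, and $w\alpha_s\le0$ otherwise.

A vector $y$ is *subharmonic on $T$* if $(\alpha_s,y)\le0$ for all $s\in T$. In that case $wy\ge y$ for all $w\in W_T$, by induction on length. Let $V_T$ be the span of the $\alpha_s$ with $s\in T$. If $T$ is irreducible and not spherical, the form is not positive definite on $V_T$. The Perron–Frobenius theorem then gives $\rho\in V_T$, subharmonic on $T$, with $\rho_s>0$ for all $s\in T$.

### 2.2 Reflection actions

Let $\mathcal D$ be a triangulated category with a bounded t-structure whose heart $\mathcal H$ has finite length. Suppose that each simple object $L$ has a *colour* $\pi(L)\in S$ and a *weight* $\xi(L)>0$. We assume that every colour occurs and that the weights take finitely many values. Put $\dim L=\xi(L)\alpha_{\pi(L)}$ and extend additively to $K_0(\mathcal D)$. Write $\dim_s$ for the $\alpha_s$-coordinate.

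Let $\mathcal H_T$ be the Serre subcategory generated by the simple objects with colours in $T$. Let $\mathcal D_T$ consist of the objects with all cohomology in $\mathcal H_T$.

**Definition 2.1.** A weak action of $A$ on $\mathcal D$ by exact autoequivalences is a *reflection action* if the following hold for all $s\in S$ and $Y\in\mathcal D$.

- **(R1)** $\sigma_s\mathcal H\subseteq\mathcal D^{[0,1]}$ and $\sigma_s\mathcal H_s=\mathcal H_s[-1]$.
- **(R2)** There is a morphism $Y\to\sigma_sY$ with cone in $\mathcal D_s$.
- **(R3)** $\dim\sigma_sY=s(\dim Y)$.

Fix a reflection action. By (R2),
$$\dim_tH^k(hY)=\dim_tH^k(Y)\qquad(h\in A_T,\ t\notin T).\tag{2.1}$$
In particular $A_T$ preserves $\mathcal D_T$. By (R1), each $a\in A^+$ preserves $\mathcal D^{\ge0}$. Hence $H^0(a-)$ is left exact on $\mathcal H$, and $H^0(aY)=H^0(aH^0Y)$ for $Y\in\mathcal D^{\ge0}$.

**Lemma 2.2.** *Let $w\in W$. Then $\sigma_w\mathcal H\subseteq\mathcal D^{[0,1]}$, and each $M\in\mathcal H$ has a subobject $N$ with*
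$$\sigma_wN\cong H^0(\sigma_wM),\qquad \sigma_w(M/N)\cong H^1(\sigma_wM)[-1].$$
*Moreover, $\sigma_w\mathcal H_s$ lies in $\mathcal H$ if $ws>w$, and in $\mathcal H[-1]$ otherwise.*

*Proof.* Suppose that the first assertion holds for $w$. Taking orthogonals gives $\sigma_w^{-1}\mathcal H\subseteq\mathcal D^{[-1,0]}$. Apply $\sigma_w^{-1}$ to the truncation triangle of $\sigma_wM$. We obtain a triangle $N\to M\to Q$ with $N\in\mathcal D^{[-1,0]}$ and $Q\in\mathcal D^{[0,1]}$. The long exact sequence shows that $N,Q\in\mathcal H$, which is the second assertion.

So $\sigma_w$ sends a simple object of colour $s$ into $\mathcal H$ or $\mathcal H[-1]$. By (R3), the sign of $w\alpha_s$ decides which. This is the third assertion.

If $ws>w$ and $M\in\mathcal H$, then $H^0(\sigma_sM)\in\mathcal H$ and $H^1(\sigma_sM)\in\mathcal H_s$. Thus $\sigma_w\sigma_sM\in\mathcal D^{[0,1]}$, and the lemma follows by induction on length. Q.E.D.

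For $w\in W_T$ and $M\in\mathcal H$, we deduce that
$$\dim H^0(\sigma_wM)=\max\{\,w(\dim N): N\subseteq M,\ M/N\in\mathcal H_T\,\}.\tag{2.2}$$
Here the maximum is a greatest element for the coordinatewise order. Indeed, every subobject $N$ satisfies $w(\dim N)\le\dim H^0(\sigma_wN)\le\dim H^0(\sigma_wM)$. The subobject of Lemma 2.2 gives equality, and its quotient lies in $\mathcal H_T$ by (2.1).

The lemma also gives
$$\Delta_T\mathcal H_T\subseteq\mathcal H_T[-1]\qquad(T\text{ spherical}).\tag{2.3}$$

### 2.3 Descents and folding

**Lemma 2.3.** *Suppose that $Y\in\mathcal D^{\ge0}$ and that $\sigma_s^{-1}Y\in\mathcal D^{\ge0}$ for all $s\in U$. Then $H^0Y$ has no non-zero subobject in $\mathcal H_U$, and $\sigma_w^{-1}Y\in\mathcal D^{\ge0}$ for all $w\in W_U$.*

*Proof.* If $L$ is simple of colour $s\in U$, then $\sigma_s^{-1}L\in\mathcal H[1]$. Hence $\operatorname{Hom}(L,Y)=\operatorname{Hom}(\sigma_s^{-1}L,\sigma_s^{-1}Y)=0$. This proves the first assertion, and shows that $\operatorname{Hom}(E,Y)=0$ for all $E\in\mathcal D_U\cap\mathcal D^{\le0}$.

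Suppose that the lowest cohomology of $\sigma_w^{-1}Y$ is in degree $k<0$. It lies in $\mathcal H_U$ by (2.1). So there is a non-zero map $\sigma_wL[-k]\to Y$ with $L\in\mathcal H_U$ simple. Its source lies in $\mathcal D_U\cap\mathcal D^{\le k+1}$, a contradiction. Q.E.D.

**Lemma 2.4.** *If $Y\in\mathcal D^{\ge0}$ and $a\in A^+$, then $\dim H^0(a\sigma_sY)\le\dim H^0(a\sigma_s^2Y)$.*

*Proof.* Axiom (R2) gives a map $H^0(\sigma_sY)\to H^0(\sigma_s^2Y)$ with kernel in $\mathcal H_s$. The kernel is zero by Lemma 2.3 applied to $\sigma_sY$. Now apply the left exact functor $H^0(a-)$. Q.E.D.

For $Y\in\mathcal D$ put
$$\mathcal R_T(Y)=\{h\in A_T:hY\in\mathcal D^{\ge0}\}.$$
This set is closed upwards in $A_T$.

**Lemma 2.5.** *If $T$ is spherical, any two elements of $\mathcal R_T(Y)$ have a common lower bound in $\mathcal R_T(Y)$.*

*Proof.* Choose a lower bound $b$ and an upper bound $c$ of the two elements in $A_T$. On the upward closed set $\mathcal R_T(Y)\cap A_T^+b$, consider the moves $h\mapsto\sigma_s^{-1}h$ that stay in the set. They terminate, since $\ell$ is bounded below.

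If the moves by $s$ and $t$ are both available at $h$, then $\Delta_{\{s,t\}}^{-1}h$ belongs to the set, by Lemma 2.3 and Section 2.1. So the moves are locally confluent, and Newman's lemma shows that they are confluent. Both given elements are obtained from $c$ by moves, so they have a common descendant. Q.E.D.

**Lemma 2.6.** *Let $T=T_1\sqcup T_2$, with $m_{st}=2$ for $s\in T_1$ and $t\in T_2$. Then $\mathcal D_T=\mathcal D_{T_1}\oplus\mathcal D_{T_2}$, and $A_{T_1}$ preserves $\mathcal D_{T_2}$.*

*Proof.* Let $L'$ and $L$ be simple of colours $s\in T_1$ and $t\in T_2$. By Lemma 2.2 and (R3), $\sigma_sL\in\mathcal H_t$. The cone in (R2) therefore lies in $\mathcal D_s\cap\mathcal D_t=0$, so $\sigma_sL\cong L$.

On the other hand, $\sigma_s^nL'\in\mathcal H[-n]$ for all $n\in\mathbb Z$. Applying $\sigma_s^n$ with $n\ll0$ shows that $\operatorname{Hom}(L',L[k])=0$. Taking $n\gg0$ shows that $\operatorname{Hom}(L,L'[k])=0$. Thus the two subcategories are mutually orthogonal, and they generate $\mathcal D_T$. Q.E.D.

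## 3. Heights on the Artin Complex

### 3.1 Vertices and heights

Let $\mathcal A_T$ be the graph whose vertices are the pairs $[s,h]=(s,A_{T\setminus s}h)$, with $s\in T$ and $h\in A_T$. We call $s$ the *type* of the vertex. The edges join $[s,h]$ to $[t,h]$ for $s\ne t$. This is the one-skeleton of the Artin complex, and it is connected if $|T|\ge2$. The map
$$\mathcal A_{T\setminus s}\to\mathcal A_T,\qquad[t,a]\mapsto[t,ah],\tag{3.1}$$
preserves edges, and its image is the set of neighbours of $[s,h]$.

Given $Y\in\mathcal D$, put $x^k[s,h]=\dim_sH^k(hY)$. This is well defined by (2.1). A vertex is *finite* if $x^k$ vanishes on it for all $k<0$.

A *datum* is a triple $(T,Y,y)$ such that $\tau^{<0}Y\in\mathcal D_T$, the vector $y\in V$ is subharmonic on $T$, and $y_t=\dim_tH^0Y$ for all $t\notin T$. The *height* of a vertex $v$ of type $s$ is
$$e(v)=\begin{cases}x^0(v)-y_s&\text{if $v$ is finite,}\\+\infty&\text{otherwise.}\end{cases}$$
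We call vertices negative or non-positive according to their height.

**Proposition 3.1.** *For any datum, a negative vertex $u$ and a non-positive vertex $v$ are joined by a path all of whose vertices, except possibly the last, are negative.*

The proof is by induction on $|T|$ and occupies the rest of this section. We assume the proposition for all proper subsets of $T$.

**Lemma 3.2.** *A path of non-positive vertices that starts at a negative vertex can be replaced by a path as in Proposition 3.1 with the same ends.*

*Proof.* Let $v_i=[s,h]$ be the first vertex of height zero on the path, and suppose that it is not the last vertex. Then $(T\setminus s,hY,y)$ is a datum, and (3.1) preserves heights. By induction we can join $v_{i-1}$ to $v_{i+1}$ through negative vertices. This removes one vertex of height zero, and we repeat. Q.E.D.

### 3.2 The spherical case

Let $T$ be spherical, let $\tau^{<0}Y\in\mathcal D_T$, and write $\mathcal R=\mathcal R_T(Y)$. If $[s,h]$ is finite, then $\tau^{<0}(hY)\in\mathcal D_{T\setminus s}$. By (2.3), $\Delta_{T\setminus s}^nh\in\mathcal R$ for large $n$. Hence
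$$\text{every finite vertex has the form $[s,h]$ with $h\in\mathcal R$.}\tag{3.2}$$

**Lemma 3.3.** *For a datum with $T$ spherical and irreducible and $|T|\ge2$, a negative vertex $u$ and a non-positive vertex $v$ are joined by a path of non-positive vertices.*

*Proof.* **Step 1: a convex function on each apartment.** Let $\Lambda=V_T^*$, with basis $(\omega_s)$ dual to $(\alpha_s)$. It is covered by the chambers of the Coxeter fan, which are spanned by the sets $\{w^{-1}\omega_s\}_{s\in T}$ for $w\in W_T$.

Fix $h\in\mathcal R$ and label the ray through $w^{-1}\omega_s$ by the vertex $[s,\sigma_wh]$. This is well defined, because the coset $W_{T\setminus s}w$ determines $A_{T\setminus s}\sigma_w$. Put $M_h=H^0(hY)$ and
$$f_h(\lambda)=\max\{\langle\lambda,\dim N-w'y\rangle: N\subseteq M_h,\ M_h/N\in\mathcal H_T,\ w'\in W_T\}.$$
The vectors $\dim N-w'y$ lie in $V_T$ and are finite in number. So $f_h$ is continuous, convex and positively homogeneous. By (2.2) and the subharmonicity of $y$,
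$$f_h\Big(w^{-1}\sum_s\mu_s\omega_s\Big)=\sum_s\mu_s\,e[s,\sigma_wh]\qquad(\mu_s\ge0).\tag{3.3}$$

Let $C_h=\{\lambda\ne0:f_h(\lambda)\le0\}$. For $\lambda\in C_h$, the smallest cone of the fan containing $\lambda$ has a ray with a non-positive label. The labels of its rays are pairwise adjacent. Its non-positive labels therefore lie in one component $\kappa_h(\lambda)$ of the subgraph spanned by the non-positive vertices. The function $\kappa_h$ is locally constant on $C_h$, since the cones of nearby points contain the cone of $\lambda$.

**Step 2: neighbouring apartments.** Let $h\in\mathcal R$ and $h'=\sigma_sh$. We claim that $\kappa_{h'}(C_{h'})\subseteq\kappa_h(C_h)$, and that $f_h$ takes a negative value if $f_{h'}$ does.

The half-space $\Lambda^+=\{\lambda:\langle\lambda,\alpha_s\rangle\ge0\}$ is the union of the chambers indexed by those $w$ with $ws>w$. For such $w$ we have $\sigma_wh'=\sigma_{ws}h$ and $\sigma_{ws}h'=\sigma_w\sigma_s^2h$. So (3.3) and Lemma 2.4 give
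$$f_h(s\lambda)=f_{h'}(\lambda)\le f_{h'}(s\lambda)\qquad(\lambda\in\Lambda^+).\tag{3.4}$$
This proves the claim about negative values. The labels agree as well, so $\kappa_{h'}(\lambda)=\kappa_h(s\lambda)$ for $\lambda\in C_{h'}\cap\Lambda^+$.

Now let $\lambda\in C_{h'}\setminus\Lambda^+$. By (3.4), $s\lambda\in C_{h'}\cap\Lambda^+$, and it suffices to join $\lambda$ to $s\lambda$ inside $C_{h'}$. The straight segment does this unless $s\lambda=-\lambda$.

In the remaining case $\lambda$ is a multiple of $(\alpha_s,-)$, and $f_{h'}(\pm\lambda)\le0$. So $\lambda$ annihilates every vector $\dim N-w'y$ in the definition of $f_{h'}$. This has two consequences.

- The vectors $w'y-y$ span a proper $W_T$-stable subspace of $V_T$. It is zero by irreducibility.
- We have $\langle\lambda,\alpha_t\rangle=0$ for every colour $t$ occurring in a quotient $M_{h'}/N\in\mathcal H_T$. To see this, apply the vanishing to the terms of a composition series of that quotient.

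Hence $f_{h'}$ is linear on the span of those $\omega_t$ with $t\in T$ and $(\alpha_s,\alpha_t)\ne0$. This subspace contains $\lambda$ and has dimension at least two. A half-plane in it, with its origin removed, joins $\lambda$ to $-\lambda$ inside $C_{h'}$. The claim follows.

**Step 3: conclusion.** Write $u=[s,h_1]$ and $v=[t,h_2]$ with $h_1,h_2\in\mathcal R$, using (3.2). Lemma 2.5 gives a common lower bound $h_0\in\mathcal R$. Apply Step 2 along chains from $h_1$ and $h_2$ down to $h_0$. The components of $u$ and $v$ both belong to $\kappa_{h_0}(C_{h_0})$, and $f_{h_0}$ takes a negative value.

Thus $C_{h_0}\cup\{0\}$ is a convex cone with non-empty interior in a space of dimension at least two. It follows that $C_{h_0}$ is connected, so $\kappa_{h_0}$ is constant. Q.E.D.

### 3.3 The non-spherical case

**Lemma 3.4.** *Let $T$ be irreducible and not spherical.*

1. *If $\tau^{<0}Y\in\mathcal D_T$, any two finite vertices are joined by a path of finite vertices.*
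2. *For any datum, any two non-positive vertices are joined by a path of non-positive vertices.*

*Proof.* We first prove (2) for vertices $u,v$ that are joined by some path of finite vertices. Take $\rho$ as in Section 2.1. For such a path let $\theta$ be the largest value of $e(z)/\rho_s$, where $z$ is a vertex of the path and $s$ is its type. There are finitely many weights, so only finitely many values of $\theta$ lie below any bound. Choose a path for which $\theta$ is least.

Suppose that $\theta>0$. For the datum $(T,Y,y+\theta\rho)$, the path is non-positive and its ends are negative. Lemma 3.2 replaces it by a path of negative vertices. This lowers $\theta$, a contradiction. Hence $\theta\le0$, as required.

Now let $u,v$ be as in (1). The graph $\mathcal A_T$ is connected and the t-structure is bounded. So there is a largest $b\le0$ such that $u,v$ are joined by a path on which $x^k=0$ for all $k<b$.

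If $b<0$, then $(T,Y[b],0)$ is a datum for which this path is finite and $u,v$ have height zero. The case already proved gives a path on which $x^k=0$ for all $k\le b$, a contradiction. This proves (1), and hence (2) in general. Q.E.D.

### 3.4 Proof of Proposition 3.1

If $T$ is irreducible and $|T|\ge2$, combine Lemma 3.2 with Lemma 3.3 or Lemma 3.4.

If $T=\{s\}$, put $e_n=e[s,\sigma_s^n]$, and suppose that $e_n$ is finite. Then $\dim H^0(\sigma_s^nY)=y+e_n\alpha_s$. Formula (2.2) and the inequality $sy\ge y$ give $e_{n+1}\ge-e_n$. Lemma 2.4 gives $e_{n+1}\le e_{n+2}\le\cdots$. Thus $e_n+e_{n'}\ge0$ for all $n'>n$, which forces $u=v$.

Finally, let $T=T_1\sqcup T_2$ be as in Lemma 2.6, with both parts non-empty. Vertices with types in different parts are adjacent, so we may assume that $u,v$ have types in $T_1$. The vertices with such types form a copy of $\mathcal A_{T_1}$.

Write $\tau^{<0}Y=Y_1\oplus Y_2$ with $Y_i\in\mathcal D_{T_i}$, and let $Y'$ be the cone of $Y_2\to Y$. Define $y'$ by replacing $y_t$ with $\dim_tH^0Y$ for $t\in T_2$. Then $(T_1,Y',y')$ is a datum. It gives the same heights on $\mathcal A_{T_1}$, because $A_{T_1}$ preserves $\mathcal D_{T_2}$. The induction hypothesis finishes the proof. Q.E.D.

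## 4. Main Theorem

### 4.1 Connectedness in the Cayley graph

We use the Cayley graph whose edges join $h$ to $\sigma_sh$.

**Proposition 4.1.** *For $Y\in\mathcal D^{\ge0}$ and $T\subseteq S$, the set $\mathcal R_T(Y)$ spans a connected subgraph.*

*Proof.* Let $\mathcal R_T^\circ(Y)$ be the component of $1$. We first show, by induction on $|T|$, that
$$\text{every finite vertex of $\mathcal A_T$ has the form $[s,h]$ with $h\in\mathcal R_T^\circ(Y)$.}\tag{4.1}$$

If $T$ is spherical, then $\mathcal R_T(Y)$ is directed and closed upwards. It is therefore connected, and (3.2) applies.

If $T$ is reducible, a vertex whose type lies in a component $T_1$ comes from $\mathcal A_{T_1}$, and induction applies.

Otherwise, Lemma 3.4(1) joins any finite vertex to a vertex $[s,1]$ through finite vertices. Suppose that $[s,h]$ has $h\in\mathcal R_T^\circ(Y)$. By (3.1) and induction, each of its finite neighbours has the form $[t,ah]$ with $a\in\mathcal R^\circ_{T\setminus s}(hY)$. Then $ah\in\mathcal R_T^\circ(Y)$. Following the path proves (4.1).

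We now prove the proposition by another induction on $|T|$, the empty case being trivial. Let $g\in\mathcal R_T(Y)$ and $s\in T$. By (4.1), $g=ah$ with $h\in\mathcal R_T^\circ(Y)$ and $a\in A_{T\setminus s}$. Then $a$ lies in $\mathcal R_{T\setminus s}(hY)$, which is connected by induction. So $g\in\mathcal R_T^\circ(Y)$. Q.E.D.

### 4.2 Main result

**Theorem 4.2.** *Let $X\in\mathcal H$ have a simple subobject of every colour. For $g\in A$, the following are equivalent:*

1. *$g\in A^+$;*
2. *$g\mathcal D^{\ge0}\subseteq\mathcal D^{\ge0}$;*
3. *$gX\in\mathcal D^{\ge0}$.*

*If $gX\cong X$ or $g\mathcal H=\mathcal H$, then $g=1$. If $g\mathcal H=\mathcal H[-k]$ with $k\neq0$, then $W$ is finite.*

*Proof.* Only (3)$\Rightarrow$(1) needs proof in the equivalence. Put $\mathcal R=\mathcal R_S(X)$. By Proposition 4.1, it suffices to show that
$$h\in A^+\ \text{ and }\ \sigma_s^{-1}h\in\mathcal R\quad\Longrightarrow\quad\sigma_s^{-1}h\in A^+.$$
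We use induction on $\ell(h)$. Lemma 2.3 and the choice of $X$ exclude $h=1$. So $h=\sigma_th'$ with $h'\in A^+$, and we may assume that $t\ne s$.

Lemma 2.3 gives $\sigma_w^{-1}h\in\mathcal R$ for all $w\in W_{\{s,t\}}$. Take $w=tst\cdots$ reduced and apply the induction hypothesis one letter at a time, starting from $h'$. This gives $\sigma_w^{-1}h\in A^+$. The length of $w$ is therefore at most $\ell(h)$, so $m_{st}<\infty$. Taking $w$ longest gives $\Delta_{\{s,t\}}^{-1}h\in A^+$, and hence $\sigma_s^{-1}h\in A^+$.

If $g$ fixes $X$ or $\mathcal H$, then $g$ and $g^{-1}$ are both positive. So $\ell(g)=0$ and $g=1$.

For the last assertion we may assume that $k>0$, after inverting $g$. Since $\sigma_w^{-1}\mathcal H\subseteq\mathcal D^{[-1,0]}$, the element $\sigma_w^{-1}g$ is positive for every $w\in W$. So the length function of $W$ is bounded. Q.E.D.

## 5. Zigzag Algebras and Spherical Objects

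### 5.1 Unfoldings

Let $\Gamma$ be a finite graph without loops, with vertex set $I$ and $n_{ij}$ edges between $i$ and $j$. Let $A(\Gamma)$ be the Artin group with labels $2,3,\infty$ for $n_{ij}=0$, $n_{ij}=1$, $n_{ij}\geq2$ respectively.

We call $\Gamma$ an *unfolding* of $(W,S)$ if it has a surjective colouring $\pi:I\to S$ and weights $\xi_i>0$ such that no edge joins vertices of one colour, and
$$\sum_{\pi(i)=s}n_{ij}\xi_i=c_{st}\,\xi_j\qquad(\pi(j)=t\neq s).\tag{5.1}$$
Every graph is an unfolding of its own Coxeter system, with weights $1$.

If $m_{st}<\infty$, each component of the subgraph with colours $s,t$ has a positive eigenvector with eigenvalue $2\cos(\pi/m_{st})$. It is therefore an $ADE$ diagram with Coxeter number $m_{st}$. In its Artin group, both alternating products of $m_{st}$ colour classes equal the Garside element [BS72, Lemma 5.8]. Thus $\sigma_s\mapsto\prod_{\pi(i)=s}\sigma_i$ defines a homomorphism $\Psi:A\to A(\Gamma)$.

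**Example 5.1.** Every Coxeter system has an unfolding. Put
$$\Omega=\prod_p\{1,\dots,m_p-1\},\qquad I=S\times\Omega,\qquad\xi_{(s,\omega)}=\prod_p\sin(\pi\omega_p/m_p),$$
where $p$ runs over the pairs $\{s,t\}$ with $m_p=m_{st}<\infty$. For such a pair, join $(s,\omega)$ to $(t,\omega')$ when $\omega'_p=\omega_p\pm1$ and all other coordinates agree. If $m_{st}=\infty$, join $(s,\omega)$ to $(t,\omega)$ by three edges and take $c_{st}=3$.

### 5.2 The categorical actions

A *zigzag algebra* of $\Gamma$ over a field $\Bbbk$ is a graded algebra $Z=Z_0\oplus Z_1\oplus Z_2$ of the following form. The part $Z_0$ has a basis of orthogonal idempotents $e_i$ with sum $1$. The part $Z_2$ has a basis of elements $X_i\in e_iZe_i$. Finally, $\dim e_iZ_1e_j=n_{ij}$, and the products $e_iZ_1e_j\times e_jZ_1e_i\to\Bbbk X_i$ are perfect pairings. We do not require $Z$ to be symmetric.

An object $P$ of a $\Bbbk$-linear dg-enhanced triangulated category is *$d$-spherical* if $\operatorname{Hom}^*(P,P)\cong\Bbbk[x]/(x^2)$ with $\deg x=d$, and composition into $\Bbbk x$ makes $\operatorname{Hom}^*(P,Y)$ and $\operatorname{Hom}^*(Y,P)$ dual finite-dimensional spaces for all $Y$. Its twist is $Y\mapsto\operatorname{cone}(\operatorname{Hom}^*(P,Y)\otimes P\to Y)$.

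We consider two settings.

- **(a)** $\mathcal D$ is the bounded homotopy category of finitely generated graded projective modules over a zigzag algebra. We put $P_i=Ze_i$ and use the convention $M(1)^n=M^{n+1}$. The generator $\sigma_i$ acts by tensoring with $(Ze_i\otimes e_iZ\to Z)$, where $Z$ is in degree zero.
- **(b)** $\mathcal D$ is generated by $2$-spherical objects $P_i$, where $\operatorname{Hom}^*(P_i,P_j)$ has dimension $n_{ij}$ and lies in degree $1$ for $i\neq j$. The generator $\sigma_i$ acts by the twist. The enhancement need not be formal.

Twists are autoequivalences. They commute when $n_{ij}=0$ and satisfy the braid relation when $n_{ij}=1$ [KS02, ST01]. Thus $A(\Gamma)$ acts in both settings.

**Theorem 5.2.** *If $\Gamma$ is an unfolding of $(W,S)$, then in both settings the action of $A$ through $\Psi$ is a reflection action. In particular it is faithful, $\Psi$ is injective, and $\Psi^{-1}(A(\Gamma)^+)=A^+$.*

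*Proof.* Consider the objects $L_{i,n}=P_i(n)[-n]$ in (a), and the objects $P_i$ in (b). They generate $\mathcal D$ and have no morphisms of negative degree. Their only morphisms of degree zero are scalars. They are therefore the simple objects of the finite length heart of a bounded t-structure [BBD82, 1.3.13–1.3.14]. Give those at $i$ the colour $\pi(i)$ and the weight $\xi_i$.

Objects at distinct vertices of one colour are orthogonal. So $\sigma_sY$ is the cone of the evaluation map from all objects of colour $s$, which gives (R2).

For $\pi(i)=s$ we have $\sigma_sL_{i,n}=L_{i,n-2}[-1]$ in (a), and $\sigma_sP_i=P_i[-1]$ in (b). A simple object at a vertex $j$ of another colour goes to an object of $\mathcal H$. Its composition factors are that simple object and $n_{ij}$ simple objects at each vertex $i$ of colour $s$. This gives (R1), and with (5.1) it gives (R3). Now apply Theorem 4.2. Q.E.D.

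The path $A_{2n-1}$, with weight $\sqrt2$ at the middle vertex and weight $1$ elsewhere, unfolds $B_n$. Extension of scalars intertwines the type $B$ action of [Nge23] with this action, so its faithfulness is a special case.

The category of [HL24] is of type (b) for the unfolding defined there, with Frobenius–Perron dimensions as weights. So their faithfulness conjecture holds. They show that it is equivalent to the simple connectivity of their distinguished component of equivariant stability conditions. Together with the $K(\pi,1)$ theorem of [Ope26a], this makes that component contractible.

The next statement says that $(A,A^+)$ is quasi-lattice ordered. For spherical and right-angled groups, see [CL02].

**Corollary 5.3.** *In every Artin group, an intersection $A^+g_1\cap A^+g_2$ is empty or has the form $A^+g$.*

*Proof.* Choose a reflection action, using Example 5.1, and choose $X$ as in Theorem 4.2. The intersection equals $\mathcal R_S(g_1^{-1}X\oplus g_2^{-1}X)$. If it is non-empty, Proposition 4.1 shows, after translation, that it is connected.

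The moves $h\mapsto\sigma_s^{-1}h$ inside it terminate, since $\ell$ is bounded below. If the moves by $s$ and $t$ are both available, Lemma 2.3 and this bound show that $m_{st}<\infty$ and that $\Delta_{\{s,t\}}^{-1}h$ lies in the set. By Newman's lemma and connectedness, all elements descend to one element $g$. Q.E.D.

### 5.3 Spherical objects of other dimensions

Let $\Gamma$ be connected, and let $P_i$ be $d$-spherical objects with $\dim\operatorname{Hom}^*(P_i,P_j)=n_{ij}$ for $i\ne j$. We call the configuration *balanced* if there are real numbers $r_i$ such that $\operatorname{Hom}^*(P_i,P_j)$ lies in degree $d/2+r_i-r_j$ for $i\neq j$. Such numbers always exist when $\Gamma$ is a tree.

Give $Z=\bigoplus\operatorname{Hom}^*(P_i,P_j)$ a *length* grading: identities have length $0$, maps between different objects have length $1$, and the classes $x$ have length $2$. For $d\neq0$, degrees show that $Z$ is a zigzag algebra. For $d=0$ we make this part of the definition. It is automatic for a tree of pairwise non-isomorphic objects.

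**Theorem 5.4.** *For $d\neq1$, the twists along a balanced configuration define a faithful action of $A(\Gamma)$.*

*Proof.* For $d=2$, shifting the objects puts us in setting (b). Suppose that $d\ge3$ or $d\le0$.

Take a strictly unital minimal $A_\infty$-model on $Z$. If $m_n$ with $n\ge3$ sends elements of total length $l$ to a non-zero element of length $l'$, then $(l-l')d/2=n-2$. This is impossible, since $l-l'\ge n-2\geq1$. So the model is formal, and we may work with dg modules over $Z$ with zero differential.

The twists lift to dg modules with an additional length grading, whose shift we write as $\langle1\rangle$. Normalise one $r_i$ to be zero. Whenever the cohomological shift is an integer, put
$$L_{i,n}=P_i\langle n\rangle[\,n(d/2-1)-r_i\,].$$
Then $\operatorname{Hom}(L_{j,n'},L_{i,n}[k])$ vanishes unless $k=n-n'$, and in that case it is the part of $\operatorname{Hom}^*(P_j,P_i)$ of length $k$. The proof of Theorem 5.2 gives a reflection action on the category generated by these objects.

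The functor $Z_0\otimes^{\mathbf L}_Z-$ sends each $L_{i,n}$ to a line and is t-exact after regrading its target. So the total dimension of its cohomology counts the composition factors of all cohomology objects. This number does not depend on the additional grading.

Suppose that $g$ acts trivially on the original category. It follows that $gL_{i,n}\cong L_{i,n+p}[-k]$, with $p,k$ depending only on $i$. Morphisms between neighbouring objects occupy a single bidegree, so $p,k$ are independent of $i$. Thus $g\mathcal H=\mathcal H[-k]$. By Theorem 4.2, either $g=1$ or $\Gamma$ is of type $ADE$. In type $ADE$, faithfulness for $d\ne1$ is the main theorem of [NV19]. Q.E.D.

**Remark 5.5.** The balancing hypothesis cannot simply be dropped. If $P_1,P_2$ form an $A_2$-configuration, then $P_1,P_2,\sigma_1P_2$ form a triangle. Their twists satisfy $\sigma_3=\sigma_1\sigma_2\sigma_1^{-1}$, which fails in the Artin group of the triangle. We prove nothing about $d=1$, which is also excluded in [NV19].

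## 6. Faithfulness of the 2-Braid Group in All Types

### 6.1 The Hecke category

Fix a realisation $\mathfrak h$ of $(W,S)$ over a field $\Bbbk$, satisfying Demazure surjectivity, and put $a_{st}=\partial_s(\alpha_t)$. The diagrammatic category requires the two-coloured projectors $JW_{m_{st}-1}$ to exist and be rotatable. By [Haz24], this holds over a coefficient ring exactly when the two-coloured quantum binomial coefficients $\left[{m_{st}\atop k}\right]$ vanish for $0<k<m_{st}$. Equivalently,
$$a_{st}=a_{ts}=0\ \text{ if }m_{st}=2,\qquad\psi_{m_{st}}(a_{st}a_{ts})=0\ \text{ if }2<m_{st}<\infty,\tag{6.1}$$
where $\psi_m$ is the minimal polynomial of $4\cos^2(\pi/m)$. As in [Haz24], we include this in the definition of a realisation.

Let $\mathscr S$ be the Hecke category of Elias and Williamson [EW16]. It is generated by objects $B_s$, polynomials, dots, trivalent vertices and $2m_{st}$-valent vertices. Its relations are as follows.

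1. The barbell, polynomial forcing, Frobenius and needle relations.
2. The relation expressing a dotted $2m_{st}$-valent vertex through the Jones–Wenzl morphism.
3. Cyclicity of the $2m_{st}$-valent vertices, two-colour associativity, and the Zamolodchikov relations other than type $H_3$. Every term of these contains a $2m_{st}$-valent vertex.
4. The $H_3$ relation, made explicit in [Nec26]. It is an identity of degree zero maps between the objects attached to two different reduced words for the longest element. We use nothing else about it.

Balancing conventions only change scalars in (2)–(4) and play no role below.

The Rouquier complexes are $F_s=(B_s\to\mathbf 1(1))$ and $F_s^{-1}=(\mathbf 1(-1)\to B_s)$, with $B_s$ in degree zero. Their tensor products define complexes $F_g$ for $g\in A$, up to homotopy equivalence.

**Theorem 6.1.** *If $F_g\cong F_{g'}$ in $K^b(\mathscr S)$, then $g=g'$.*

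For the geometric realisation over $\mathbb R$ or $\mathbb C$, the category $\mathscr S$ is equivalent to that of Soergel bimodules [EW16, Lib08]. So Theorem 6.1 contains Rouquier's original conjecture.

The functor below follows the one in [Nge23], which adapts Jensen's type $A$ construction; see also [MT19] for dihedral groups. We use non-symmetric zigzag algebras to reach all Cartan matrices, and a lifting argument to reach all characteristics.

### 6.2 A zigzag algebra for each Cartan matrix

We may assume that $\Bbbk$ is algebraically closed. In characteristic zero put $\mathcal O=\Bbbk$. Otherwise, let $\mathcal O$ be the discrete valuation ring obtained from the Witt vectors of $\Bbbk$ by adjoining the $2m_{st}$-th roots of unity for all finite $m_{st}$. Let $K$ be an algebraic closure of the fraction field of $\mathcal O$.

The Cartan matrix lifts to a matrix $(\tilde a_{st})$ over $\mathcal O$ satisfying (6.1). Indeed, for $2<m_{st}<\infty$, the product $a_{st}a_{ts}$ lifts to a root $\delta^2$ of $\psi_{m_{st}}$ with $\delta\in\mathcal O$. If one entry is non-zero, lift it arbitrarily and solve for the other. If both are zero, lift both to $\delta$.

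Take the graph of Example 5.1. We choose numbers $r_b\in K^\times$ for its oriented edges, with $r_br_{b^*}=1$ for the reversed edge $b^*$, so that
$$\sum_{b:\,j\to i,\ \pi(i)=s}r_b=\tilde a_{ts}\qquad(\pi(j)=t\ne s).\tag{6.2}$$

For $p=\{s,t\}$ with $2<m_p<\infty$, choose $q$ such that $q^2$ is a primitive $m_p$-th root of unity and $(q+q^{-1})^2=\tilde a_{st}\tilde a_{ts}$. With the usual quantum integers $[n]$, put
$$r_b=\frac{\tilde a_{ts}}{[2]}\cdot\frac{[\omega'_p]}{[\omega_p]}\qquad\text{for }b:(t,\omega)\to(s,\omega').$$
Then (6.2) follows from $[n-1]+[n+1]=[2][n]$ and $[0]=[m_p]=0$.

For $m_{st}=\infty$, assign to the three edges from $(t,\omega)$ to $(s,\omega)$ the roots of $z^3-\tilde a_{ts}z^2+\tilde a_{st}z-1$. Their sum is $\tilde a_{ts}$, and the sum of their inverses is $\tilde a_{st}$.

Choose $\nu_b\in K^\times$ with $\nu_b/\nu_{b^*}=r_b$. Let $Z$ be the zigzag algebra over $K$ in which the oriented edges form a basis of $Z_1$, with $bb^*=\nu_bX_j$ for $b:j\to i$ and all other products of edges zero.

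### 6.3 The monoidal functor

Put $U_s=\bigoplus_{\pi(i)=s}Ze_i\otimes e_iZ(1)$ and $z_s=\sum_{\pi(i)=s}X_i$. We have
$$U_s\otimes_ZU_s=\bigoplus_{\pi(i)=s}Ze_i\otimes e_iZe_i\otimes e_iZ(2).$$
Represent the trivalent vertices by the maps
$$x\otimes y\mapsto x\otimes e_i\otimes y,\qquad x\otimes z\otimes y\mapsto\operatorname{tr}(z)\,x\otimes y,$$
where $\operatorname{tr}(e_i)=0$ and $\operatorname{tr}(X_i)=1$. Represent the dots by the multiplication map $\beta_s:U_s\to Z$ and by
$$\gamma_s(1)=\sum_{\pi(i)=s}\Big(X_i\otimes e_i+e_i\otimes X_i+\sum_{b:\,i\to j}\nu_b^{-1}\,b^*\otimes b\Big).$$
This element commutes with $Z$. For example, if $b$ starts at a vertex $i$ of colour $s$, both $b\gamma_s(1)$ and $\gamma_s(1)b$ equal $X_i\otimes b$. Both products with $b^*$ equal $b^*\otimes X_i$.

The Frobenius relations follow by substitution in these formulae, and the needle relation is $\operatorname{tr}(e_i)=0$. Equation (6.2) and evaluation on the generators $e_i\otimes e_i$ give
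$$\begin{gathered}\beta_s\gamma_s=\sum_t\tilde a_{ts}z_t,\qquad z_s\otimes\mathrm{id}_{U_s}+\mathrm{id}_{U_s}\otimes z_s=\gamma_s\beta_s,\\ z_t\otimes\mathrm{id}_{U_s}=\mathrm{id}_{U_s}\otimes z_t=0\quad(t\ne s).\end{gathered}\tag{6.3}$$
These are the barbell and polynomial forcing relations for the variables $z_t$, with $\partial_s(z_t)=\delta_{st}$.

Let $\mathcal G$ be the additive, graded, $\mathcal O$-linear monoidal category of bimodules generated by the $U_s$, these four maps and the $z_s$. The one-colour relations rewrite any diagram as a combination of forests, each component meeting the boundary, with a polynomial in the leftmost region (compare [EL17]). There are finitely many such forests up to the Frobenius relations. So the morphisms of a fixed degree between two objects form a finitely generated $\mathcal O$-module. It is free, because it lies in a $K$-vector space.

**Proposition 6.2.** *There is a monoidal functor $G$ from the Bott–Samelson subcategory of $\mathscr S$ to $\mathcal G\otimes_{\mathcal O}\Bbbk$. It sends $B_s$ to $U_s$, dots and trivalent vertices to the maps above, $f\in\mathfrak h^*$ to $\sum_s\partial_s(f)z_s$, and all $2m_{st}$-valent vertices to zero.*

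*Proof.* The relations (1) follow from the preceding calculations. It suffices to check polynomial forcing on linear polynomials, and there it follows from (6.3) and $\partial_s(sf)=-\partial_s(f)$. The relations (3) hold trivially.

For (2), put $m=m_{st}$. The projector $JW_{m-1}$ exists over $\mathcal O$ by (6.1), and by uniqueness it specialises to those over $\Bbbk$ and $K$. It defines an idempotent of $U_sU_tU_s\cdots$, with $m$ factors. The Jones–Wenzl morphism is obtained by attaching two dots to this idempotent. So it suffices to show that the idempotent vanishes over $K$.

Over $K$, the quantum integers $[1],\dots,[m-1]$ are non-zero. For $0\le n\le m-1$, let $E_n$ be the summand cut out by $JW_n$ in the alternating product with $n+1$ factors. Wenzl's recursion gives
$$E_nU_u\cong E_{n+1}\oplus E_{n-1}\qquad(1\le n\le m-2),$$
where $u$ is the next colour [Eli16].

Each $E_n$ is a sum of bimodules $Ze_i\otimes e_jZ(1)$ with $\pi(i)=s$. Their multiplicities are therefore entries of $p_n(N)$. Here $N$ is the adjacency matrix of the subgraph with colours $s,t$, and
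$$p_0=1,\qquad p_1=x,\qquad p_{n+1}=xp_n-p_{n-1}.$$
Each component of this subgraph is a path with $m-1$ vertices, whose characteristic polynomial is $p_{m-1}$. Thus $E_{m-1}=0$.

For (4), we show that there are no non-zero degree zero maps between the bimodules attached to two different reduced words for the longest element of $H_3$. Let $m_{st}=5$, $m_{tu}=3$ and $m_{su}=2$. A word with $s$ next to $u$ gives the zero bimodule. So assume that both words, which have length $15$, have $t$ in every second position.

Write $\{x_1\cdots x_k\}$ for the word $tx_1t\cdots tx_kt$. The words $\{uu\}$ and $\{sss\}$ are not reduced. Neither are
$$\{usu\}=uts\,utut,\qquad\{ssuss\}=stst\,sus\,tsts.$$
The only sequence of six letters $s,u$ avoiding these four patterns is $sussus$. Consequently no sequence of seven letters avoids them.

Both words therefore have the form $x\{sussus\}x'$, and $x$ determines $x'$ because the product is the longest element. So the two words begin with different letters. Their bimodules are sums of modules $Ze_i\otimes e_jZ(1)$, where $\pi(i)$ is the first letter. There is no non-zero degree zero map between two such sums with different first letters. Q.E.D.

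### 6.4 Proof of Theorem 6.1

It suffices to show that $F_g\cong\mathbf 1$ implies $g=1$. Choose a word for $g$, and let $\widetilde F$ be the corresponding tensor product of the complexes $(U_s\to Z(1))$ and $(Z(-1)\to U_s)$ in $\mathcal G$. Proposition 6.2 gives a homotopy equivalence $\mathbf 1\to\widetilde F$ over $\mathcal G\otimes\Bbbk$.

We lift it to $\mathcal O$; in characteristic zero there is nothing to do. Let $C=\operatorname{Hom}^\bullet(\mathbf 1,\widetilde F)$, formed from the degree zero morphisms of $\mathcal G$. This is a bounded complex of finite free $\mathcal O$-modules, and $H^1(C\otimes\Bbbk)=0$. The universal coefficient sequence and Nakayama's lemma give $H^1(C)=0$. Hence $H^0(C)\to H^0(C\otimes\Bbbk)$ is onto, and the equivalence lifts to a chain map $\varphi$.

The endomorphism complex of the cone of $\varphi$ is bounded, finite free and has acyclic reduction. It is therefore acyclic, so the cone is contractible. Thus $\widetilde F\simeq Z$ as complexes of graded $Z$-bimodules.

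In setting (a) of Section 5.2, the complex $(U_s\to Z(1))$ acts as $\sigma_s$ followed by $(1)[-1]$. The complex $(Z(-1)\to U_s)$ is its inverse, by the one-colour relations. The shift $(1)[-1]$ commutes with the action and permutes the simple objects $L_{i,n}$. So $\widetilde F\simeq Z$ implies $g\mathcal H=\mathcal H$. Theorems 5.2 and 4.2 now give $g=1$. Q.E.D.
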